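\documentclass[11pt, reqno]{amsart}
\usepackage[a4paper, margin=2.5cm]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\mc}{mc}
\DeclareMathOperator{\df}{def}

\title{Tur\'an's Theorem in Random Block Graphs, Almost up to the Clique Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tur\'an's theorem says that a largest $K_{r+1}$-free subgraph of a complete graph is $r$-colorable. For fixed $r$ the same is known to hold in sufficiently dense random graphs. We prove that it holds for almost every clique size that a random graph contains. In $G(n,p)$ it is true, with high probability, simultaneously for all $r\le \omega-O(\ln\ln n)$ if $p$ is constant, and for all $r\le\omega-O(1)$ if $p\le 1/\ln n$, where $\omega$ is the clique number. The result extends to assortative stochastic block models with any number of blocks. The main tool shows that, after the edges at a few vertices are revealed, an arbitrary random graph contains the cliques predicted by an inhomogeneous random graph with independent edges. It also gives a stability theorem that is uniform in $r$ and $p$, and it lowers the bound on the Folkman number of $K_s$ from $2^{O(s^3)}$ to $2^{O(s^2)}$.
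\end{abstract}

\maketitle

\section{Introduction \& Main Result}

\subsection*{Cliques and Colorings of Random Graphs}

In the binomial random graph $G(n,p)$ the clique number $\omega$ and the chromatic number $\chi$ are far apart. For constant $p$, with high probability (w.h.p.), the first is about $2\ln n/\ln(1/p)$, while the second has order $n/\ln n$. Bollob\'as~\cite{Bol} found the asymptotic value of $\chi$ by proving a robustness statement: independent sets of nearly maximum size (equivalently, cliques of the complement) survive the deletion of almost all vertices, no matter which.

What happens if an adversary deletes \emph{edges}? One way to push the clique number down to $r$ is to color the vertices with $r$ colors and delete the monochromatic edges. By Tur\'an's theorem, this is the only optimal way in a complete graph. Let us call a graph $G$ \emph{$r$-Tur\'an} if every $K_{r+1}$-free subgraph of $G$ with the maximum number of edges is $r$-colorable. Clearly, $G$ is not $r$-Tur\'an when $\omega(G)\le r<\chi(G)$.

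Babai, Simonovits and Spencer~\cite{BSS} showed in 1990 that $G(n,1/2)$ is w.h.p.\ $2$-Tur\'an. Brightwell, Panagiotou and Steger~\cite{BPS} extended this to every fixed $r$ and $p\ge n^{-c(r)}$, and DeMarco and Kahn~\cite{DK} found the order of the threshold for every fixed $r$. Approximate versions, again for fixed $r$, are due to Conlon and Gowers~\cite{CG} and to Schacht~\cite{Sch}, and also follow from the container method~\cite{BMS,ST}.

Cliques whose size is comparable to $\omega$ have been out of reach of these methods. For the related problem of counting $K_{r+1}$-free graphs, containers reach $r\le(\ln n)^{1/4}$ in~\cite{BBCLMS}. The efficient container lemma of Balogh and Samotij~\cite{BS} reaches $r\le \ln n/(121\ln\ln n)$, and its authors expected that new ideas would be needed to remove the iterated logarithm.

\subsection*{Stochastic Block Model}

Martinsson, Panagiotou, Su and Truji\'c~\cite{MPST} carried the theorem of Bollob\'as over to random block graphs; see also Isaev and Kang~\cite{IK}. Their main lemma is an exponential bound on the probability that such a graph has no independent set of a given admissible type. This lemma is our starting point. We show that an estimate of this kind, for a general matrix of edge probabilities, also controls random graphs with \emph{dependent} edges. In particular, it controls the graph that the adversary leaves behind.

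We work with the following block model. Let $[n]=V_1\cup\dots\cup V_k$ be a partition, and let $0<p\le p_1,\dots,p_k<1$. A pair $e$ is an edge with probability $p_e=p_i$ if $e\subseteq V_i$ and with probability $p_e=p$ otherwise, independently of all other pairs. We call the result an \emph{assortative block graph} and write $p^*=\max_i p_i$. All parameters, including $k$ and the sizes of the parts, may depend on $n$ arbitrarily. The choice $p^*=p$ gives $G(n,p)$.

\subsection{Main results}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that an assortative block graph is w.h.p.\ $r$-Tur\'an simultaneously for all integers $r\ge2$ that satisfy
\begin{equation}\label{eq:range}
  n p^{r/2}\ \ge\ \Big(\frac{\ln n}{p(1-p^*)}\Big)^{C}.
\end{equation}
\end{theorem}

The left-hand side of~\eqref{eq:range} equals $1$ at $r=2\ln n/\ln(1/p)$. For $G(n,p)$ the theorem therefore stops just short of the trivial obstruction $r\ge\omega$.

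\begin{corollary}\label{cor:gnp}
Let $G\sim G(n,p)$.
\begin{enumerate}[(a)]
\item If $p\in(0,1)$ is fixed, then w.h.p.\ $G$ is $r$-Tur\'an for all $2\le r\le\omega(G)-C_p\ln\ln n$, where $C_p$ depends only on $p$.
\item If $p\le1/\ln n$, then w.h.p.\ $G$ is $r$-Tur\'an for all $2\le r\le\omega(G)-C'$, where $C'$ is an absolute constant.
\end{enumerate}
\end{corollary}

Passing to complements, part (a) describes exactly how robust the independent sets of a dense random graph are. Every cheapest way of lowering the independence number to $r$ by adding edges consists of partitioning the vertices into $r$ sets and turning each of them into a clique.

On the way we transfer F\"uredi's form~\cite{Fur} of the stability theorem to random graphs, under a weaker assumption on $p$.

\begin{theorem}\label{thm:stab}
Let $n$ be sufficiently large, let $G$ be an assortative block graph, and let $r\ge2$ and $\ell\ge\max\{r,\,p^*/p,\,\ln n\}$ be integers with $np^{(r+2)/2}\ge\ell^{260}$. With probability at least $1-1/\ell$, every $K_{r+1}$-free subgraph $F\subseteq G$ can be made $r$-colorable by deleting at most
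\[
  \frac{p^*}{p}\Big(\Big(1-\frac1r\Big)e(G)-e(F)\Big)+\frac{pn^2}{\ell}
\]
edges. In particular, this quantity is non-negative.
\end{theorem}

The exponent $(r+2)/2$ is the right one. If $np^{(r+2)/2}\to0$, then the expected number of copies of $K_{r+1}$ in $G(n,p)$ is $o(pn^2/r)$, and one can delete an edge from each. So Theorem~\ref{thm:stab} is a version of the results of~\cite{CG,Sch} for cliques that holds for all $r$ at once, at the price of a factor $(r\ln n)^{O(1)}$ in the number of vertices.

The same tool applies to edge colorings. Let $R(s;t)$ be the $t$-color Ramsey number of $K_s$. The \emph{Folkman number} $f(s;t)$ is the least order of a $K_{s+1}$-free graph in which every $t$-coloring of the edges has a monochromatic $K_s$. R\"odl, Ruci\'nski and Schacht~\cite{RRS} gave the first bound of exponential type. The best one we know of is $f(s;t)\le R(s;t)^{O(s^2)}$, from~\cite{BS}.

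\begin{theorem}\label{thm:folkman}
For all $s\ge3$ and $t\ge2$ we have $f(s;t)\le R(s;t)^{O(s)}$, with an absolute implied constant. In particular, $f(s;2)\le2^{O(s^2)}$.
\end{theorem}

Note that for $G(n,p)$ and fixed $r$, the range of $p$ in~\cite{DK} is wider than the one in Theorem~\ref{thm:main}. We also do not determine the last value of $r$ for which the Tur\'an property holds, and we expect that the iterated logarithm is not needed.

\begin{conjecture}
For fixed $p$, Corollary~\ref{cor:gnp}(a) holds with a constant in place of $C_p\ln\ln n$.
\end{conjecture}

\subsection{Dependent random graphs}

Once the adversary has fixed a strategy, the remaining graph $F$ is a random graph about whose distribution we know very little. We reveal all edges of $F$ at a small set of vertices. An entropy argument shows that the edges inside a still smaller random set are then close to independent. Here ``close'' means that the relative entropy is smaller than the exponent in Janson's inequality. We lose a polylogarithmic factor for each \emph{vertex} of the clique, and no factor for each of its edges. This is why we can get so near to the clique number.

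Conditioning on a few coordinates to remove correlations is known as pinning; see Montanari~\cite{Mon} and Raghavendra and Tan~\cite{RT}. Kozma and Samotij~\cite{KS} used it, revealing random edges, to study lower tails. Conditioning on a sample of vertices is familiar from the theory of exchangeable arrays. For induced Ramsey numbers, subgraphs of logarithmic size in $G(n,1/2)$ were handled with containers in~\cite{ACDFM}.

To pass from stability to the exact result we follow the plan of~\cite{BSS,BPS}. It requires control of the nearly maximum cuts, a theme developed further in~\cite{DK,HSZ}. We obtain a bound that is uniform in $r$ by a short resampling argument.

Section~\ref{sec:cliques} contains the general tool. Theorems~\ref{thm:stab} and~\ref{thm:main} are proved in Section~\ref{sec:color}. In Section~\ref{sec:special} we derive Corollary~\ref{cor:gnp}, show that some assumption on the block probabilities is necessary, and prove Theorem~\ref{thm:folkman}.

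\section{Cliques}\label{sec:cliques}

Given numbers $q_e\in[0,1]$ indexed by the pairs in $[n]$, put $q(T)=\prod_{e\subseteq T}q_e$ for $T\subseteq[n]$. We call a vertex set $I$ \emph{$(p,\eta)$-feasible for $q$} if
\[
  q(T)\ge p^{\binom{|T|}2}\eta^{|T|}\qquad\text{for all }T\subseteq I.
\]
As with the admissible types of~\cite{MPST}, the condition is imposed on every substructure. We use Janson's inequality~\cite[Theorem~2.14]{JLR} in a weighted form.

\begin{theorem}[Janson's inequality]\label{thm:janson}
Consider a graph in which each pair $e$ is an edge with probability $q_e$, independently. Let $\cI$ be a family of vertex sets of size at least two, with weights $w_I\ge0$, and put
\[
  \mu=\sum_{I\in\cI}w_I\,q(I),\qquad
  \overline\Delta=\sum_{\substack{(I,J)\in\cI^2\\|I\cap J|\ge2}}w_Iw_J\Pr[I\text{ and }J\text{ are cliques}].
\]
If $\mu>0$, then the probability that no member of $\cI$ is a clique is at most $e^{-\mu^2/(2\overline\Delta)}$.
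\end{theorem}

For integer weights this is the usual inequality with $I$ listed $w_I$ times. The general case follows by scaling and continuity. The next lemma is the analogue of the main lemma of~\cite{MPST} for a general matrix.

\begin{lemma}\label{lem:indep}
Consider a graph with independent edges and edge probabilities $q_e$. Let $s\ge2$, and let $\nu$ be a probability distribution on $s$-sets that are $(p,\eta)$-feasible for $q$. Suppose that $\nu(\{I:T\subseteq I\})\le c\,x^{|T|}$ for every $T$, and that $sx/\eta\le y\le\frac12p^{(s+1)/2}$. Then the probability that no set in the support of $\nu$ is a clique is at most $\exp(-p/(4cy^2))$.
\end{lemma}

\begin{proof}
Take $w_I=\nu(I)/q(I)$, so that $\mu=1$. Fixing $I$ and summing over $T=I\cap J$ gives
\[
  \overline\Delta=\sum_{|I\cap J|\ge2}\frac{\nu(I)\nu(J)}{q(I\cap J)}
  \le\sum_{j=2}^s\binom sj c\,x^j\eta^{-j}p^{-\binom j2}
  \le\frac{cy^2}{p}\sum_{j=2}^s\big(y\,p^{-(j+1)/2}\big)^{j-2}\le\frac{2cy^2}p,
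\]
where we used $\binom j2-1=(j-2)(j+1)/2$. Now apply Theorem~\ref{thm:janson}.
\end{proof}

We now drop the assumption of independence. A \emph{random colored graph} is a random vector $X=(X_e)$, indexed by the pairs in $[n]$, with entries in $\{0,1,\dots,t\}$ and an arbitrary joint distribution. The value $0$ means that $e$ is absent, and a value $i\ge1$ means that $e$ is an edge of color $i$. Only $t=1$ is needed for Theorems~\ref{thm:main} and~\ref{thm:stab}.

\begin{proposition}\label{prop:model}
Let $A\ge400$, $3\le s\le M\le A$ and $1\le t\le A$ be integers, and let $p\in(0,1)$. Suppose that
\[
  \ln n\le A\qquad\text{and}\qquad np^{(s+1)/2}\ge A^{26}.
\]
Let $X$ be a random colored graph that never contains a monochromatic $K_s$ and satisfies $\Pr[X_e\ne0]\le Ap$ for all $e$. Then there is an event $\cE$ with $\Pr[\cE]\ge e^{-pn^2/A}$ and the following property. For each color $i\ge1$, less than a $1/A$ fraction of the $M$-subsets of $[n]$ contain an $s$-set that is $(p,1/A)$-feasible for the numbers $q_e=\Pr[X_e=i\mid\cE]$.
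\end{proposition}

\begin{proof}
Let $H$ denote entropy, with natural logarithms. If $z=\Pr[X_e\ne0]$, then $H(X_e)\le z\ln(e/z)+z\ln t$. Since $z\ln(e/z)$ increases on $[0,1]$ and $\ln(1/p)\le\ln n\le A$, we get
\begin{equation}\label{eq:ent}
  H(X_e)\le Ap\,(1+A+\ln A)\le3A^2p.
\end{equation}
Set $L=A^{11}$ and $m=\lfloor n/L^2\rfloor$. For vertex sets $P$ and $S$, let $X_{\partial P}$ consist of the entries indexed by pairs that meet $P$, and let $X_S$ consist of the entries indexed by pairs inside $S$.

\smallskip
\emph{Choosing the event.} Let $h(a)$ be the average of $H(X_e\mid X_{\partial P})$ over all $a$-sets $P$ and all pairs $e$ disjoint from $P$. Conditioning does not increase entropy, so $h$ is non-increasing. Hence some $a\in\{0,m,\dots,(L-1)m\}$ satisfies
\[
  h(a)-h(a+m)\le h(0)/L\le3A^2p/L.
\]
For disjoint sets $P$ and $S$ of sizes $a$ and $m$, define
\[
  \tau(P,S)=\sum_{e\subseteq S}H(X_e\mid X_{\partial P})-H(X_S\mid X_{\partial P}).
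\]
If $e\subseteq S$, then every other pair inside $S$ meets $S\setminus e$. The chain rule therefore gives
\[
  H(X_S\mid X_{\partial P})\ge\sum_{e\subseteq S}H\big(X_e\mid X_{\partial(P\cup(S\setminus e))}\big).
\]
So the average of $\tau(P,S)$ is at most $\binom m2\big(h(a)-h(a+m-2)\big)\le\frac32A^2pm^2/L$. Fix a set $P$ for which the average over $S$ obeys this bound. From now on, $S$ is a uniformly random $m$-subset of $[n]\setminus P$.

For a possible value $z$ of $X_{\partial P}$, let $\tau_z(S)\ge0$ be the relative entropy of the law of $X_S$, given $X_{\partial P}=z$, with respect to the product of its marginals. The expectation of $\tau_z(S)$ over $z$ is $\tau(P,S)$. The expectation of $-\ln\Pr[X_{\partial P}=z]$ over $z$ is $H(X_{\partial P})$, which is at most $3A^2pn^2/L$ by~\eqref{eq:ent} and $a\le n/L$. Two applications of Markov's inequality yield a value $z$ such that the event $\cE=\{X_{\partial P}=z\}$ satisfies
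\begin{equation}\label{eq:tau}
  \E_S\,\tau_z(S)\le\frac{5A^2pm^2}{L}=\frac{5pm^2}{A^9}
  \qquad\text{and}\qquad
  -\ln\Pr[\cE]\le\frac{9A^2pn^2}{L}\le\frac{pn^2}A.
\end{equation}

\smallskip
\emph{Verifying the property.} Fix a color $i$. Call an $M$-set \emph{good} if it contains a feasible $s$-set, and suppose that at least a $1/A$ fraction of the $M$-sets are good. A random $M$-set meets $P$ with probability at most $M/L\le1/(2A)$. Thus the expected fraction of good sets among the $M$-subsets of $S$ is at least $1/(2A)$. With probability at least $1/(4A)$, this fraction is at least $1/(4A)$.

Fix such an $S$. Choose a good $M$-subset of $S$ uniformly at random, and let $\nu$ be the law of its lexicographically first feasible $s$-subset. Then $\nu(\{I:T\subseteq I\})\le4A(A/m)^{|T|}$ for all $T$. Since $mp^{(s+1)/2}\ge A^4/2\ge 2A^3$, Lemma~\ref{lem:indep} applies with $c=4A$, $x=A/m$, $\eta=1/A$ and $y=A^3/m$. It shows that, under the product of the conditional marginals, $S$ contains no $K_s$ of color $i$ with probability at most $\exp(-pm^2/(16A^7))$.

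Under the true conditional law the same event has probability one. If a probability measure is supported on a set to which a second measure gives mass $\varepsilon$, then its relative entropy with respect to the second measure is at least $\ln(1/\varepsilon)$. Hence $\tau_z(S)\ge pm^2/(16A^7)$, and so
\[
  \E_S\,\tau_z(S)\ge\frac{pm^2}{64A^8}.
\]
As $A>320$, this contradicts~\eqref{eq:tau}.
\end{proof}

Conditioning on an event as likely as $\cE$ hardly changes the edge probabilities of the host graph. We record this standard fact for later use.

\begin{lemma}\label{lem:marg}
Let $G$ have independent edges with probabilities $p_e$. Let $\cD$ be an event of positive probability, and put $\pi_e=\Pr[e\in G\mid\cD]$. For every $\lambda\in(0,1]$,
\[
  \sum_e|\pi_e-p_e|\le\lambda\sum_ep_e+\frac1\lambda\ln\frac1{\Pr[\cD]}.
\]
\end{lemma}

\begin{proof}
Let $Y=\sum_e\operatorname{sgn}(\pi_e-p_e)\,(\one_{e\in G}-p_e)$. The left-hand side is $\E[Y\mid\cD]$. From $e^z\le1+z+z^2$ for $|z|\le1$ we get $\E e^{\lambda Y}\le\exp(\lambda^2\sum_ep_e)$. By Jensen's inequality, $\exp(\lambda\E[Y\mid\cD])\le\E e^{\lambda Y}/\Pr[\cD]$, and the claim follows.
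\end{proof}

\section{Colorable Subgraphs}\label{sec:color}

In this section we prove Theorem~\ref{thm:stab} and then Theorem~\ref{thm:main}. An \emph{$r$-partition} is an ordered partition into $r$ possibly empty classes. A pair is \emph{inner} if it lies in one class, and \emph{crossing} otherwise.

\subsection{Stability}

We begin with a weighted version of the degree majorization argument of Erd\H os, in the form given to it by F\"uredi~\cite{Fur}; compare also~\cite{BBCLMS}. Let $g\colon[n]^2\to[0,1]$ be symmetric with $g(v,v)=0$. Write $g[U]$ for the sum of $g$ over the unordered pairs in $U$, and $g[\Pi]$ for its sum over the inner pairs of a partition $\Pi$. A sequence $v_1,\dots,v_{r+1}$ is \emph{$\eta$-heavy} if $\prod_{j<i}g(v_j,v_i)\ge\eta$ for all $i$. For $\eta>0$ its vertices are necessarily distinct.

\begin{lemma}\label{lem:furedi}
Let $r\ge2$, $1/n\le\eta<1$ and $M\le n$ satisfy $(r+1)(1-\eta)^{\lfloor M/(r+1)\rfloor}\le1/2$. Suppose that fewer than half of the $M$-subsets of $[n]$ contain an $\eta$-heavy sequence. Then every $U\subseteq[n]$ has an $r$-partition $\Pi$ with
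\[
  g[U]+g[\Pi]\le\Big(1-\frac1r\Big)\binom{|U|}2+6r\eta n|U|.
\]
\end{lemma}

\begin{proof}
Put $N=|U|$ and $b=\lceil\eta n\rceil$, so that $b+\eta N\le3\eta n$. For non-negative functions $x,y$ on $U$ write $|x|=\sum_vx(v)$ and $\langle x,y\rangle=\sum_{u,v}x(u)y(v)g(u,v)$.

Consider the following process, starting from $x_0\equiv1$. In step $i$, let $W_i=\{v\in U:x_{i-1}(v)\ge\eta\}$. If $|W_i|<b$, stop. Otherwise let $B_i$ consist of the $b$ vertices $v\in W_i$ with the largest values of $d_i(v)=\sum_ux_{i-1}(u)g(u,v)$. Choose any $v_i\in B_i$, and set
\[
  x_i(u)=x_{i-1}(u)\,g(u,v_i),\qquad y_i=x_{i-1}-x_i.
\]
If $r+1$ vertices are chosen, then they form an $\eta$-heavy sequence.

Suppose that $r+1$ vertices are chosen no matter how the choices are made. Sample $r+1$ groups of $\lfloor M/(r+1)\rfloor$ independent uniform vertices of $[n]$, and try to choose $v_i$ from the $i$th group. Each step fails with probability at most $(1-\eta)^{\lfloor M/(r+1)\rfloor}$, so we succeed with probability at least $1/2$. The sample can be extended to a uniformly random $M$-set, and this contradicts our assumption.

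Hence some run stops after choosing $j\le r$ vertices, and then $|x_j|\le b+\eta N\le3\eta n$. For $i\le j$ and $v\in W_i\setminus B_i$ we have $d_i(v)\le d_i(v_i)=|x_i|$. The remaining vertices have $d_i(v)\le N$ and total $y_i$-weight at most $b+\eta N$. Therefore
\[
  \langle x_{i-1},x_{i-1}\rangle-\langle x_i,x_i\rangle+\langle y_i,y_i\rangle
  =2\langle y_i,x_{i-1}\rangle=2\sum_vy_i(v)d_i(v)\le2|y_i||x_i|+6\eta nN.
\]
We sum this over $i\le j$. Note that $\langle x_j,x_j\rangle\le|x_j|^2$, and that by the Cauchy--Schwarz inequality
\[
  2\sum_i|y_i||x_i|+|x_j|^2=N^2-\sum_i|y_i|^2\le N^2-\frac{(N-|x_j|)^2}r\le\Big(1-\frac1r\Big)N^2+3\eta nN.
\]
The result is
\[
  2g[U]+\sum_i\langle y_i,y_i\rangle\le\Big(1-\frac1r\Big)N^2+(6r+3)\eta nN.
\]
Now put each $v\in U$, independently, into class $i$ with probability $y_i(v)$, and into class $1$ with the remaining probability $x_j(v)$. Then $2\,\E g[\Pi]\le\sum_i\langle y_i,y_i\rangle+2|x_j|N$. Thus some $\Pi$ satisfies
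\[
  g[U]+g[\Pi]\le\Big(1-\frac1r\Big)\frac{N^2}2+\Big(3r+\frac92\Big)\eta nN.
\]
This implies the claim, since $\eta n\ge1$ and $3r+5\le6r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Let $\cB$ be the event that the conclusion fails, and suppose that $\Pr[\cB]>1/\ell$. For each graph $G\in\cB$ fix a subgraph $F=F(G)$ that witnesses the failure. Conditioned on $\cB$, the graph $F$ is a random $K_{r+1}$-free graph with $\Pr[e\in F\mid\cB]\le\ell p^*\le\ell^2p$. Apply Proposition~\ref{prop:model} to it with
\[
  t=1,\qquad s=r+1,\qquad M=\ell^7,\qquad A=\ell^{10}.
\]
We obtain an event $\cD=\cB\cap\cE$ with $-\ln\Pr[\cD]\le\ln\ell+pn^2/\ell^{10}\le2pn^2/\ell^{10}$. Define
\[
  \pi_e=\Pr[e\in G\mid\cD],\qquad q_e=\Pr[e\in F\mid\cD],\qquad g_e=\min\{1,\,q_e/p_e\}.
\]
Since $q_e\le\pi_e$, we have $0\le q_e-p_eg_e\le|\pi_e-p_e|$. Lemma~\ref{lem:marg} with $\lambda=\ell^{-5}$ gives
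\begin{equation}\label{eq:close}
  \sum_e(q_e-p_eg_e)\le\sum_e|\pi_e-p_e|\le pn^2/\ell^4.
\end{equation}

Let $\eta=\ell^{-5}$. As $q_e\ge pg_e$, the vertices of a sequence that is $\eta$-heavy for $g$ form a set that is $(p,\eta)$-feasible, and hence $(p,1/A)$-feasible, for $q$. By the choice of $\cE$, Lemma~\ref{lem:furedi} applies. We use it for $U=[n]$, which gives a partition $\Pi$, and for each $U=V_i$, where we discard the partition. This yields
\[
  \sum_ep_eg_e=p\,g\big[[n]\big]+\sum_{i}(p_i-p)\,g[V_i]
  \le\Big(1-\frac1r\Big)\sum_ep_e-p\,g[\Pi]+6r\eta p^*n^2.
\]
Write $D=\E[(1-1/r)e(G)-e(F)\mid\cD]$. By~\eqref{eq:close} and $r\eta p^*\le p/\ell^3$, the last inequality implies $p\,g[\Pi]\le D+7pn^2/\ell^3$. Given $\cD$, the expected number of inner edges of $F$ with respect to $\Pi$ is therefore at most
\[
  p^*g[\Pi]+\frac{pn^2}{\ell^4}\le\frac{p^*}pD+\frac{8pn^2}{\ell^2}.
\]
By the choice of $F$, however, this expectation exceeds $(p^*/p)D+pn^2/\ell$. This is a contradiction.
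\end{proof}

\subsection{Large cuts}

For the rest of the section we are in the setting of Theorem~\ref{thm:main}, and $n$ is large. Put
\[
  \ell=\Big\lceil\Big(\frac{\ln n}{p(1-p^*)}\Big)^2\Big\rceil,
\]
and fix an integer $r\ge2$ satisfying~\eqref{eq:range}. Then $r\le2\ln n/\ln(1/p)\le2\ln n/(1-p)$. If $C$ is large enough, we have
\begin{equation}\label{eq:param}
  np^{r/2}\ge\ell^{4000},\qquad r\le2\sqrt\ell,\qquad\ln n\le\sqrt\ell,\qquad p(1-p^*)\ge1/\sqrt\ell.
\end{equation}
There are at most $2\sqrt\ell$ values of $r$, and $\ell\to\infty$. It thus suffices to show that $G$ is $r$-Tur\'an with probability $1-O(\ell^{-2/3})$, uniformly in $r$.

For an $r$-partition $\Pi$ let $\cut_G(\Pi)$ be the number of crossing edges of $G$. Let $\mc(G)$ be its maximum over all $\Pi$, and call $\df_G(\Pi)=\mc(G)-\cut_G(\Pi)$ the \emph{deficit} of $\Pi$. Define
\[
  Z=\max_\Pi\big|\cut_G(\Pi)-\E\cut_G(\Pi)\big|.
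\]
By Hoeffding's lemma, each of the $r^n$ centered variables is subgaussian with variance parameter at most $n^2/8$. The standard bound for the maximum of such variables gives
\begin{equation}\label{eq:Z}
  \E Z\le\tfrac n2\sqrt{\ln(2r^n)}\le n^{3/2}\sqrt{\ln\ell}.
\end{equation}

The next lemma says that few sets occur as classes of nearly maximum cuts. The reason is that otherwise a slight resampling of $G$ would increase the expected maximum cut. Let $m=\lfloor n/\ell^5\rfloor$, and let $\cU(G)$ be the family of sets of size at least $m$ that are a class of some $r$-partition with deficit at most $\ell^7n$.

\begin{lemma}\label{lem:few}
With probability $1-O(\ell^{-2/3})$ we have $|\cU(G)|\le(n+1)^{2m}$.
\end{lemma}

\begin{proof}
Obtain $G'$ from $G$ by resampling each pair independently with probability $\delta=\ell^{-18}$. The graphs $G$ and $G'$ have the same law. Given $G$, the variables
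\[
  \xi_e=\one_{e\in G'}-(1-\delta)\one_{e\in G}-\delta p_e
\]
are independent, have mean zero, are bounded by $1$ in absolute value, and have variance at least $\delta p_e(1-p_e)\ge\delta/\ell$. For every $\Pi$,
\begin{equation}\label{eq:resample}
  \mc(G')\ge\cut_{G'}(\Pi)\ge\mc(G)-\df_G(\Pi)-\delta Z+\sum_{e\text{ crossing }\Pi}\xi_e.
\end{equation}
Taking $\Pi$ of deficit zero, we see that $\E[\mc(G')\mid G]\ge\mc(G)-\delta Z$ for every $G$.

Now fix $G$ with $|\cU(G)|>(n+1)^{2m}$. By the pigeonhole principle, some $m$-set $P$ is contained in more than $(n+1)^m$ members of $\cU(G)$. The Sauer--Shelah lemma~\cite{Sau} states that a family of more than $\sum_{j<m}\binom nj$ subsets of $[n]$ shatters an $m$-set. Hence there is an $m$-set $W$ with the following property: for every $W'\subseteq W$, some partition $\Pi(W')$ of deficit at most $\ell^7n$ has a class $U$ with $P\subseteq U$ and $U\cap W=W'$. In particular, $W\cap P=\varnothing$.

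For $v\in W$ let $h_v=\sum_{u\in P}\xi_{uv}$. Its variance satisfies $\sigma_v^2\ge\delta m/\ell\ge1$, and $\E h_v^4\le3\sigma_v^4+\sigma_v^2\le4\sigma_v^4$. By H\"older's inequality, $\E|h_v|\ge\sigma_v^3/(\E h_v^4)^{1/2}\ge\sigma_v/2$. Thus $\E\max\{h_v,0\}\ge\sigma_v/4$.

Apply~\eqref{eq:resample} to $\Pi(W')$ with $W'=\{v\in W:h_v<0\}$. The crossing pairs between $P$ and $W$ contribute exactly $\sum_{v\in W}\max\{h_v,0\}$. All other $\xi_e$ are independent of $W'$, so their contribution has mean zero. It follows that
\[
  \E[\mc(G')\mid G]-\mc(G)+\delta Z\ge\frac m4\sqrt{\frac{\delta m}\ell}-\ell^7n\ge\frac{n^{3/2}}{20\,\ell^{17}}.
\]
The left-hand side is non-negative for every $G$, and its expectation is $\delta\,\E Z$. By~\eqref{eq:Z} and Markov's inequality, $\Pr[|\cU(G)|>(n+1)^{2m}]\le20\sqrt{\ln\ell}/\ell$.
\end{proof}

Call a pair $uv$ \emph{poor} for $\Pi$ if some class of $\Pi$ contains fewer than $n/\ell^3$ common neighbors of $u$ and $v$ in $G$.

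\begin{lemma}\label{lem:props}
With probability $1-O(\ell^{-2/3})$, the graph $G$ has the following properties.
\begin{enumerate}[(i)]
\item If $\df_G(\Pi)\le n^2/\ell^{13}$, then all classes of $\Pi$ have size at least $n/(2r)$.
\item If $\df_G(\Pi)\le n^2/\ell^{13}$, then at most $2\ell^6n$ pairs are poor for $\Pi$.
\item If $\df_G(\Pi)\le4\ell^6n$, then no pair is poor for $\Pi$.
\item Let $1\le j\le r$, let $B_1,\dots,B_j$ be disjoint sets of size at least $n/\ell^4$, and let $Y$ be a set of at most $n^2/\ell^{13}$ pairs. Then $G\setminus Y$ contains a clique with one vertex in each $B_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By~\eqref{eq:Z} we may assume $Z\le\ell n^{3/2}$. Let $U_1,\dots,U_r$ be the classes of $\Pi$. The number of crossing pairs is $(1-1/r)n^2/2-\frac12\sum_j(|U_j|-n/r)^2$, and at most $(1-1/r)|V_i|^2/2$ of them lie in $V_i$. Hence
\[
  \E\cut_G(\Pi)\le\Big(1-\frac1r\Big)\sum_ep_e+n-\frac p2\sum_j\Big(|U_j|-\frac nr\Big)^2.
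\]
By averaging, some partition has expected cut at least $(1-1/r)\sum_ep_e$. So if $\Pi$ has a class smaller than $n/(2r)$, then $\df_G(\Pi)\ge pn^2/(8r^2)-n-2Z>n^2/\ell^{13}$.

\smallskip
(ii) We first show that for every set $B$ with $|B|\ge n/\ell^3$, fewer than $\ell^5$ vertices have fewer than $p|B|/2$ neighbors in $B$. For a fixed set $X$ of size $\ell^5$, the number of edges between $X$ and $B\setminus X$ has mean at least $0.9\,\ell^5p|B|\ge\ell n$. By Chernoff's inequality it is below $\ell^5p|B|/2$ with probability $e^{-\Omega(\ell n)}$. A union bound over the at most $4^n$ choices of $(B,X)$ proves the assertion.

By (i) and~\eqref{eq:param}, every class $U$ of $\Pi$ satisfies $p^2|U|/4\ge n/\ell^3$. All but at most $r\ell^5$ vertices $u$ have at least $p|U|/2$ neighbors in every class $U$. For each such $u$, applying the assertion to the sets $N(u)\cap U$ shows that at most $r\ell^5$ pairs $uv$ are poor. In total there are at most $2r\ell^5n\le2\ell^6n$ poor pairs.

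\smallskip
(iii) Fix a pair $uv$ and let $G^-=G-u-v$. Let $\cU_{uv}$ be the family of sets of size at least $n/(3r)$ that are a class of some $r$-partition of $V(G^-)$ with deficit at most $5\ell^6n$ in $G^-$. Adding $u$ and $v$ to a partition, or removing them, changes the deficit by at most $2n$. Since we may add them to any class we like, $\cU_{uv}\subseteq\cU(G)$.

The family $\cU_{uv}$ is determined by $G^-$. Given $G^-$, the number of common neighbors of $u$ and $v$ in a fixed $U\in\cU_{uv}$ is a sum of independent indicators with mean at least $p^2n/(3r)\ge2n/\ell^3$. It is less than $n/\ell^3$ with probability at most $e^{-n/(4\ell^3)}$. So the probability that $|\cU(G)|\le(n+1)^{2m}$ and yet this happens for some $uv$ and some $U\in\cU_{uv}$ is at most
\[
  n^2(n+1)^{2m}e^{-n/(4\ell^3)}\le e^{-n/\ell^4}.
\]
By Lemma~\ref{lem:few} we may assume that it never happens. If $\df_G(\Pi)\le4\ell^6n$ and $U$ is a class of $\Pi$, then $U\setminus\{u,v\}\in\cU_{uv}$ by (i). Thus $uv$ is not poor.

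\smallskip
(iv) The case $j=1$ is trivial. Fix $j\ge2$, the sets $B_i$, and $Y$. A uniformly random transversal of the sets $B_i$ contains a pair from $Y$ with probability at most $|Y|(\ell^4/n)^2\le1/2$. Let $\nu$ be the uniform distribution on the other transversals. Lemma~\ref{lem:indep}, with $c=2$, $x=\ell^4/n$, $\eta=1$ and $y=\ell^5/n$, bounds the failure probability by $\exp(-pn^2/(8\ell^{10}))\le\exp(-n^2/\ell^{11})$. The number of choices for $j$, the sets $B_i$ and $Y$ is at most $r(r+1)^n\,n^{2n^2/\ell^{13}}\le\exp(n^2/\ell^{12})$, so a union bound finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

By~\eqref{eq:param}, Theorem~\ref{thm:stab} applies with $\ell^{13}$ in place of $\ell$. With probability $1-O(\ell^{-2/3})$, its conclusion and the four properties in Lemma~\ref{lem:props} all hold. We show that $G$ is then $r$-Tur\'an.

Let $F$ be a largest $K_{r+1}$-free subgraph of $G$, so that $e(F)\ge\mc(G)\ge(1-1/r)e(G)$. Choose an $r$-partition $\Pi$ for which the set $Q$ of inner edges of $F$ is as small as possible. Theorem~\ref{thm:stab} gives $|Q|\le n^2/\ell^{13}$. Let $Y$ be the set of crossing edges of $G$ that are missing from $F$. From $e(F)=\cut_G(\Pi)-|Y|+|Q|\ge\mc(G)$ we obtain
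\begin{equation}\label{eq:budget}
  \df_G(\Pi)+|Y|\le|Q|\le n^2/\ell^{13}.
\end{equation}

Every vertex lies in fewer than $n/\ell^4$ edges of $Q$. Otherwise, by the minimality of $Q$, it would have at least $n/\ell^4$ neighbors in $F$ in each of the $r$ classes. Lemma~\ref{lem:props}(iv) would then give a $K_r$ of $F$ in its neighborhood, and so a $K_{r+1}$ in $F$.

Let $X$ be the set of vertices that lie in at least $n/(4\ell^3)$ edges of $Y$. Then $|X|\le8\ell^3|Y|/n$. Hence at most $8|Y|/\ell\le|Q|/2$ edges of $Q$ meet $X$.

Every edge $uv\in Q$ that avoids $X$ is poor. If not, $u$ and $v$ would have at least $n/(2\ell^3)$ common neighbors in $F$ in each of the other $r-1$ classes. Lemma~\ref{lem:props}(iv) would then extend $uv$ to a $K_{r+1}$ in $F$.

Consequently, at least $|Q|/2$ pairs are poor for $\Pi$. By Lemma~\ref{lem:props}(ii) we have $|Q|\le4\ell^6n$, and so $\df_G(\Pi)\le4\ell^6n$ by~\eqref{eq:budget}. Now Lemma~\ref{lem:props}(iii) says that no pair is poor. Therefore $Q=\varnothing$, that is, $F$ is $r$-colorable.\qed

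\section{Special Cases}\label{sec:special}

\subsection{One block}

\begin{proof}[Proof of Corollary~\ref{cor:gnp}]
Put $r_0=2\ln n/\ln(1/p)$ and $s=\lceil r_0\rceil+2$. The expected number of copies of $K_s$ in $G(n,p)$ is at most $(np^{(s-1)/2})^s\le p^{s/2}\le1/n$. Thus w.h.p.\ $\omega(G)\le r_0+2$. For $p^*=p$, condition~\eqref{eq:range} reads
\[
  r\le r_0-\frac{2C}{\ln(1/p)}\,\ln\frac{\ln n}{p(1-p)}.
\]
For fixed $p$ the subtracted term is $O(\ln\ln n)$. For $p\le1/\ln n$ we have $\ln n/(p(1-p))\le p^{-3}$, so the term is at most $6C$.
\end{proof}

\subsection{Five blocks in a cycle}

Theorem~\ref{thm:main} is false for general matrices of block probabilities. Take five parts of size $n/5$, arranged in a cycle. Let the edge probability be $1/2$ between consecutive parts and $1/50$ for all other pairs. The edges between consecutive parts form a triangle-free graph, which w.h.p.\ has $(1/10+o(1))n^2$ edges.

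A bipartition cuts at most four pairs of any five-cycle. Averaging over the five-cycles that run through the parts in order, it cuts at most $4/5$ of the pairs between consecutive parts. Its expected cut is therefore at most $(2/25+1/100)n^2$. By Hoeffding's inequality and a union bound, w.h.p.\ every bipartite subgraph has at most $(9/100+o(1))n^2$ edges. So this block graph is w.h.p.\ not $2$-Tur\'an.

\subsection{Edge colorings and Folkman numbers}

As in~\cite{RRS,BS}, we use a random graph whose density lies between the Ramsey threshold for $K_s$ and the density at which copies of $K_{s+1}$ become common.

\begin{proof}[Proof of Theorem~\ref{thm:folkman}]
Let $R=R(s;t)$, so that $R\ge\max\{6,s,t\}$. A uniformly random coloring shows that $R\ge t^{s/6}$, because $s^2/6+1-\binom s2<0$ for $s\ge3$. Let $A=R^c$ for a sufficiently large absolute integer $c$, and set
\[
  p=A^{-54},\qquad n=A^{26+27(s+1)}=R^{O(s)}.
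\]
Then $np^{(s+1)/2}=A^{26}$, $np^{(s+2)/2}=1/A$ and $\ln n\le A$.

Let $G\sim G(n,p)$, and obtain $F$ from $G$ by deleting all edges that lie in a $K_{s+1}$. The expected number of deleted edges is at most $\binom n2p\,(np^{(s+2)/2})^{s-1}\le pn^2/(2A)$. So the event $\cB$ that at most $pn^2/A$ edges are deleted has probability at least $1/2$.

Suppose that for every $G\in\cB$ the graph $F$ has a $t$-coloring without a monochromatic $K_s$, and fix one. Conditioned on $\cB$, this defines a random colored graph $X$ with $\Pr[X_e\ne0\mid\cB]\le2p$. Apply Proposition~\ref{prop:model} with $M=R$, and put $\cD=\cB\cap\cE$. Lemma~\ref{lem:marg} with $\lambda=A^{-1/2}$, together with the definition of $\cB$, gives
\[
  \sum_e\big|\Pr[X_e\ne0\mid\cD]-p\big|\le4pn^2/\sqrt A.
\]
Thus all but at most $8n^2/\sqrt A$ pairs $e$ have a color $i(e)\ge1$ with $\Pr[X_e=i(e)\mid\cD]\ge p/(2t)$. At least half of the $R$-sets contain no exceptional pair. By the definition of $R$, each of them contains an $s$-set on which $i(e)$ is constant. Since $(2t)^{s/2}\le R^6\le A$, this $s$-set is $(p,1/A)$-feasible for the conditional probabilities of its color.

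Hence, for some color, at least a $1/(2t)\ge1/A$ fraction of the $R$-sets contain a feasible $s$-set. This contradicts Proposition~\ref{prop:model}. So for some $G\in\cB$ every $t$-coloring of the $K_{s+1}$-free graph $F$ has a monochromatic $K_s$, and $f(s;t)\le n$. The last assertion follows from $R(s;2)\le4^s$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACDFM} L.~Arag\~ao, M.~Campos, G.~Dahia, R.~Filipe, and J.~P.~Marciano. An exponential upper bound for induced Ramsey numbers. Preprint, 2025.

\bibitem{BSS} L.~Babai, M.~Simonovits, and J.~Spencer. Extremal subgraphs of random graphs. \emph{J. Graph Theory}, 14:599--622, 1990.

\bibitem{BBCLMS} J.~Balogh, N.~Bushaw, M.~Collares, H.~Liu, R.~Morris, and M.~Sharifzadeh. The typical structure of graphs with no large cliques. \emph{Combinatorica}, 37:617--632, 2017.

\bibitem{BMS} J.~Balogh, R.~Morris, and W.~Samotij. Independent sets in hypergraphs. \emph{J. Amer. Math. Soc.}, 28:669--709, 2015.

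\bibitem{BS} J.~Balogh and W.~Samotij. An efficient container lemma. \emph{Discrete Anal.}, Paper No.~17, 2020.

\bibitem{Bol} B.~Bollob\'as. The chromatic number of random graphs. \emph{Combinatorica}, 8:49--55, 1988.

\bibitem{BPS} G.~Brightwell, K.~Panagiotou, and A.~Steger. Extremal subgraphs of random graphs. \emph{Random Structures Algorithms}, 41:147--178, 2012.

\bibitem{CG} D.~Conlon and W.~T.~Gowers. Combinatorial theorems in sparse random sets. \emph{Ann. of Math.}, 184:367--454, 2016.

\bibitem{DK} B.~DeMarco and J.~Kahn. Tur\'an's theorem for random graphs. arXiv:1501.01340.

\bibitem{Fur} Z.~F\"uredi. A proof of the stability of extremal graphs, Simonovits' stability from Szemer\'edi's regularity. \emph{J. Combin. Theory Ser. B}, 115:66--71, 2015.

\bibitem{HSZ} I.~Hoshen, W.~Samotij, and M.~Zhukovskii. Stability of large cuts in random graphs. Preprint, 2024.

\bibitem{IK} M.~Isaev and M.~Kang. On the chromatic number in the stochastic block model. arXiv:2109.00737.

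\bibitem{JLR} S.~Janson, T.~{\L}uczak, and A.~Ruci\'nski. \emph{Random Graphs}. Wiley, 2000.

\bibitem{KS} G.~Kozma and W.~Samotij. Lower tails via relative entropy. arXiv:2104.04850.

\bibitem{MPST} A.~Martinsson, K.~Panagiotou, P.~Su, and M.~Truji\'c. The chromatic number of dense random block graphs. arXiv:2007.07700.

\bibitem{Mon} A.~Montanari. Estimating random variables from random sparse observations. \emph{European Trans. Telecommun.}, 19:385--403, 2008.

\bibitem{RT} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. In \emph{Proc. SODA}, pages 373--387, 2012.

\bibitem{RRS} V.~R\"odl, A.~Ruci\'nski, and M.~Schacht. An exponential-type upper bound for Folkman numbers. \emph{Combinatorica}, 37:767--784, 2017.

\bibitem{Sau} N.~Sauer. On the density of families of sets. \emph{J. Combin. Theory Ser. A}, 13:145--147, 1972.

\bibitem{ST} D.~Saxton and A.~Thomason. Hypergraph containers. \emph{Invent. Math.}, 201:925--992, 2015.

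\bibitem{Sch} M.~Schacht. Extremal results for random discrete structures. \emph{Ann. of Math.}, 184:333--365, 2016.

\end{thebibliography}

\end{document}
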